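\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Singular solutions to the symmetric $p$-Laplace system]{Singular solutions to the symmetric $p$-Laplace system for $1<p<3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<3/2$ we construct, in all large dimensions, minimizers of the $p$-energy of the symmetric gradient that are not locally Lipschitz.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the symmetric $p$-Laplace system
\begin{equation}\label{Equation}
\dv\left(|Eu|^{p-2}Eu\right)=0,\qquad Eu:=\tfrac12\left(\nabla u+\nabla u^T\right).
\end{equation}
Here $u$ maps a domain in $\mathbb R^n$ to $\mathbb R^n$, and $|\cdot|$ is the Euclidean norm of a matrix. Solutions are understood to lie in $W^{1,p}_{loc}$ and to satisfy (\ref{Equation}) weakly. By convexity they are exactly the local minimizers of $\int|Eu|^p\,dx$. The system describes materials whose strain is the power $1/(p-1)$ of the stress. In models of creep this power is typically larger than $2$, which corresponds to $1<p<3/2$.

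We first recall what happens for the full gradient. Minimizers of smooth, uniformly convex functionals of $\nabla u$ can be singular (see \cite{Ne}, \cite{SY}, \cite{MS}). The integrands in these examples are designed to fit a given singular map, and the situation is much better for integrands that depend only on $|\nabla u|$. By a fundamental theorem of Uhlenbeck \cite{U}, minimizers of $\int|\nabla u|^p\,dx$ are $C^{1,\alpha}$ in every dimension when $p\geq2$. The same is true when $1<p<2$, by work of Tolksdorf \cite{T} and Acerbi--Fusco \cite{AF}. The key fact is that a power of $|\nabla u|$ is a subsolution to a scalar elliptic equation.

This argument breaks down for $|Eu|$, and it is a long-standing problem whether the conclusion survives (see e.g.\ the discussion in \cite{BK}). For (\ref{Equation}) and closely related systems there is a partial regularity theory \cite{FS}, and there are $C^{1,\alpha}$ results in the plane \cite{KMS}. In general dimensions one has estimates of Sobolev type (see \cite{BR}, \cite{BD} and the recent preprint \cite{S}). These results leave open whether the gradient is locally bounded when $n\geq3$.

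We show that for each $1<p<3/2$ the analogue of Uhlenbeck's theorem is false. The examples are homogeneous and axially symmetric, and they persist for the smooth integrand $(1+|Eu|^2)^{p/2}$. They require $n$ to be large depending on $p$; we do not settle the case $n=3$.

\section{Results}
Our main result is:

\begin{thm}\label{Main}
Let $1<p<3/2$. For all $n\geq n_0(p)$ there is a solution $u$ to (\ref{Equation}) on $\mathbb R^n$ that is homogeneous of degree $\lambda$, with
$$n^{-1/2}\leq1-\lambda\leq n^{-1/4}.$$
Away from the origin, $u$ is smooth and $Eu\neq0$.
\end{thm}

\noindent Since $|Eu|$ is comparable to $|x|^{\lambda-1}$, we get:

\begin{cor}
For $p$ and $n$ as above, there is a minimizer of $\int_{B_1}|Eu|^p\,dx$ with smooth boundary data such that $Eu\notin L^r(B_{1/2})$ for every $r\in[n^{3/2},\infty]$.
\end{cor}

\noindent Thus interior Calder\'on--Zygmund estimates for (\ref{Equation}) fail for large exponents, even with zero right side.

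It is common to remove the singularity of (\ref{Equation}) at $Eu=0$ by modifying the integrand. This does not restore regularity:

\begin{thm}\label{Nondegenerate}
For $p$, $n$ and $\lambda$ as in Theorem \ref{Main}, the functional
$$\int_{B_1}(1+|Ev|^2)^{p/2}\,dx$$
has a minimizer $v\in C^\infty(\overline{B_1}\setminus\{0\})$, subject to its own boundary data, such that $|Ev|$ is comparable to $|x|^{\lambda-1}$.
\end{thm}

We prove Theorem \ref{Main} in Section \ref{MainSection}, and deduce Theorem \ref{Nondegenerate} from it in Section \ref{NondegenerateSection}. Section \ref{Questions} collects a few questions.

\section{Proof of Theorem \ref{Main}}\label{MainSection}
We solve an ODE in the polar angle, starting on the axis of symmetry, and choose two parameters so that the solution can be reflected across the equator. Throughout we write
$$q=p-1\in(0,1/2),\qquad m=n-2,\qquad \eps=m^{-1/2},\qquad \Lambda=1-\lambda.$$
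The restriction on $p$ enters through the fact that
\begin{equation}\label{Integrable}
\int_0^\infty(1+y)^{1-1/q}\,dy<\infty.
\end{equation}

\begin{rem}
The idea is as follows. For $n$ large, one entry of $Eu$ dominates the others near the equator. Where it changes sign, the coefficient $|Eu|^{p-2}$ is comparatively large. This produces a thin stiff layer, across which the size of the solution jumps from $M$ to $M^{1/(2q)}\gg M$. A very small value of $\Lambda$ is enough to trigger a sequence of such jumps. The parity of their number decides whether $\Lambda>0$ is compatible with the reflection.
\end{rem}

\subsection{Reduction to an ODE System}
Let $R=|x|$, let $\theta\in[0,\pi]$ be the angle between $x$ and $e_n$, and let $e_R,\,e_\theta$ be the corresponding unit vectors. We take
$$u=R^\lambda\left(f(\theta)e_R+g(\theta)e_\theta\right).$$
On the unit sphere the entries of $Eu$ are
$$(Eu)_{RR}=\lambda f,\qquad (Eu)_{\theta\theta}=f+g_\theta=:b/\eps,\qquad (Eu)_{R\theta}=\tfrac12(f_\theta-\Lambda g)=:c,$$
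and on the remaining $m$ directions $Eu$ is $d:=f+g\cot\theta$ times the identity. Set
$$N=\eps|Eu|=\left(b^2+d^2+\eps^2(\lambda^2f^2+2c^2)\right)^{1/2},\qquad \nu=N^{q-1}.$$
The stress $|Eu|^{p-2}Eu$ is homogeneous of degree $-q\Lambda$, so the two components of (\ref{Equation}) read
\begin{align*}
(\nu c)_\theta+m\cot\theta\,\nu c&=\nu\left(b/\eps+md-(n-1-q\Lambda)\lambda f\right),\\
(\nu b/\eps)_\theta+m\cot\theta\,\nu(b/\eps-d)&=-(n-q\Lambda)\nu c.
\end{align*}
We magnify near the equator by putting
$$t=\frac{\theta-\pi/2}{\eps},\quad h=\frac{\cot\theta}{\eps},\quad \omega=\sin^m\theta,\quad \rho=\omega\nu,\quad P=\rho b,\quad Q=\rho c.$$
Primes denote derivatives in $t$. We have $\omega'=h\omega$ and $d=f+\eps hg$. As $n\to\infty$, $h\to-t$ and $\omega\to e^{-t^2/2}$ locally smoothly. The equations become
\begin{equation}\label{ODE}
\begin{cases}
f'=\eps(2Q/\rho+\Lambda g),\\
g'=P/\rho-\eps f,\\
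P'=-\gamma Q+\eps h\rho d,\\
Q'=P+\rho F,\qquad F:=hg+\sigma f,
\end{cases}
\end{equation}
where
$$\gamma=(n-q\Lambda)/m,\qquad \sigma=\eps\left(\Lambda(n-1+q\lambda)-1\right).$$

The map $(b,c)\mapsto(P,2\eps^2Q)$ is the gradient of the strictly convex, superlinear function $\omega N^p/p$. Hence (\ref{ODE}) is a smooth ODE for $(f,g,P,Q)$ wherever $N>0$, and in particular wherever $(P,Q)\neq0$. Since $\omega N^q=\rho N$ is the length of the vector $(P,\,\rho d,\,\eps\lambda\rho f,\,\sqrt2\eps Q)$, we have
\begin{equation}\label{Size}
\max\{|P|,\ \eps|Q|,\ \omega|d|^q\}\leq\omega N^q\leq|P|+2\eps|Q|+|d|^q+|\eps f|^q.
\end{equation}
Here we used that $\rho|d|\leq|d|^q$, and the analogous bound for $\eps\lambda f$.

The system (\ref{ODE}) is invariant under
\begin{equation}\label{Reflection}
(t,f,g,P,Q)\mapsto(-t,-f,g,-P,Q).
\end{equation}
Our goal is therefore a solution for $t\leq0$, with $\Lambda>0$, that is regular on the axis and satisfies
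\begin{equation}\label{Goal}
f=P=0\quad\text{at }t=0.
\end{equation}

We use two parameters
$$(T,A)\in\mathcal R:=[T_0,T_1]\times[A_0^{-1},A_0].$$
Given an even integer $j$ with $(2q)^{j-1}<1/2$, and a small $\kappa>0$, we define
\begin{equation}\label{Parameters}
M_i=(A/\eps)^{(2q)^{j-i}}\quad(0\leq i\leq j),\qquad L=M_0,\qquad \Lambda=\kappa\eps LT^2.
\end{equation}
The constants will be fixed in the order $\kappa,\,T_0,\,j,\,T_1,\,A_0$, and then $n$ is taken large. We write $o(1)$ for quantities that tend to zero as $n\to\infty$, uniformly on $\mathcal R$. Note that
$$L\to\infty,\quad L\leq\eps^{-1/2},\quad M_{i+1}^q=M_i^{1/2},\quad \eps M_{j-1}=o(1),\quad L=o(M_j^q),$$
and that $\gamma=1+o(1)$ and $\sigma=(1+o(1))\kappa LT^2$.

\subsection{Solving Near the Axis}
In this subsection the implicit constants depend only on $q$.

\begin{lem}\label{Axis}
If $\kappa$ is small and $T_0$ is large, then for large $n$ there is a solution to (\ref{ODE}) on $-\pi/(2\eps)<t\leq-T$ such that $u$ extends to a $C^1$ map across the positive $x_n$-axis, and $Eu\neq0$ up to and including this axis. Its values at $t=-T$ depend continuously on $(T,A)$, and satisfy
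\begin{equation}\label{Data}
f=1+o(1),\qquad \left|\frac bL-1\right|+\left|\frac g{LT}+1\right|+\left|\frac c{LT}+1\right|\leq\frac14.
\end{equation}
\end{lem}

\begin{proof}
Write $x=(x',x_n)$, $e_r=(x'/|x'|,0)$, $S=\sin\theta$, $C=\cos\theta$ and $H=mC/S$. Dots denote derivatives in $\theta$, and $\odot$ is the symmetrized tensor product. For $0<\theta\leq\pi/2-\eps T$ we look for
$$u=\frac L\eps\,x_n^{-\Lambda}v,\qquad v=(d_1(\theta)x',\,d_2(\theta)x_n),\qquad d_1(0)=\frac\eps L,\quad d_2(0)=1.$$
The unknown is $Y=(Y_1,Y_2)$, defined by
$$\dot d_1=C(2Y_1+Y_2),\qquad \dot d_2=2CY_1-S^2Y_2/C.$$
We measure it in the norm
$$\|Y\|=\sup\frac{|Y|+|\dot Y|/H}{W},\qquad W:=\frac{T^2S}{mC^2}.$$
On our interval $W$ is increasing, $W\leq2S$, $HW=T^2/C$, $mC^2\geq T^2/2$ and $H\geq T/\eps$. Integrating gives
\begin{equation}\label{Slow}
|d_2-1|\lesssim\|Y\|,\qquad |d_1-\eps/L|\lesssim T^2\eps^2|\log\eps|\,\|Y\|=o(\eps/L)\|Y\|.
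\end{equation}
In particular, for $\|Y\|\leq1$ we have $md_1^2=o(1)$ and $m\Lambda d_1=(1+o(1))\kappa T^2$.

We have $E(x_n^{-\Lambda}v)=x_n^{-\Lambda}X$, where
$$X=\operatorname{diag}(d_1,\dots,d_1,\lambda d_2)-\Lambda d_1\frac SC\,e_r\odot e_n+(2CY_1e_R+SY_2e_\theta)\odot e_\theta.$$
With $w=(q-1)\log|X|$, the system (\ref{Equation}) on the unit sphere is
\begin{equation}\label{AxisEquation}
\dv Ev+\dot w\,Xe_\theta=\Lambda\dv(v\odot e_n/x_n)+q\Lambda Xe_n/C.
\end{equation}
For a vector $\xi$ let $[\xi]=(\xi\cdot e_R/C,\ \xi\cdot e_\theta/S)$. Direct computation gives
\begin{align*}
[\dv Ev]&=\dot Y+H(Y_1,\,Y_1+Y_2)-\tfrac SCY+\tfrac CS(0,\,4Y_1+2Y_2),\\
2C\,[\dv(v\odot e_n/x_n)]&=((m+1)d_1+SY_2)(1,-1)-d_1\left(\tfrac{S^2}{C^2},1\right)-S(2Y_1,Y_2),\\
{}[Xe_n]&=\lambda d_2(1,-1)-\tfrac{\Lambda d_1}2\left(\tfrac{S^2}{C^2},1\right)+\left(-SY_1,\,\tfrac{C^2}SY_1-SY_2\right),
\end{align*}
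and $[Xe_\theta]=V+Y$, where
$$V=\left(\lambda d_2+\tfrac\Lambda2d_1\right)S\,(-1,1)+d_1\left(1+\tfrac{\Lambda S^2}{2C^2}\right)\left(S,\tfrac{C^2}S\right).$$
Furthermore,
$$|X|^2=\lambda^2d_2^2+\left(m+1+\tfrac{\Lambda^2S^2}{2C^2}\right)d_1^2+2C^2Y_1(2V_1+Y_1)+S^2Y_2(2V_2+Y_2).$$

Suppose that $\|Y\|\leq\eta$, with $\eta$ small. By (\ref{Slow}), up to errors $O(\eta+\kappa)+o(1)$ we have
$$|X|=1,\qquad (V_1+Y_1)/S=-1,\qquad S(V_2+Y_2)=S^2.$$
The terms in the derivative of $|X|^2$ that do not contain $\dot Y$ are bounded by a multiple of
$$|Y|/C+md_1C|Y|+\Lambda^2d_1^2S/C^3\lesssim SHW\left(T^{-2}\|Y\|+o(1)\right).$$
Thus the main part of $\dot w/S$ is $(q-1)(S^2\dot Y_2-2C^2\dot Y_1)$, and (\ref{AxisEquation}) takes the form
\begin{equation}\label{FixedPoint}
\mathsf A\dot Y+H\mathsf BY=HW\,\mathcal N(Y),
\end{equation}
with
$$\mathsf A=I+(q-1)S^2\begin{pmatrix}2C^2&-S^2\\-2C^2&S^2\end{pmatrix},\qquad \mathsf B=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
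The formulae above show that $\sup|\mathcal N(0)|\lesssim\kappa+o(1)$. Since (\ref{Slow}) applies to differences as well, they also show that $\mathcal N$ is Lipschitz from $\{\|Y\|\leq\eta\}$ to $L^\infty$, with constant $O(\eta+\kappa+T^{-2})+o(1)$.

The matrix $\mathsf B^{-1}\mathsf A$ has trace $2+2(q-1)S^2\geq2q$ and determinant $1+(q-1)(1-C^4)\geq q$. The eigenvalues of $\mathsf M=\mathsf A^{-1}\mathsf B$ therefore have positive real part on $[0,\pi/2]$. Let $\mathsf G(\theta)$ be the smooth, positive definite solution to $\mathsf M^T\mathsf G+\mathsf G\mathsf M=I$. Since $H$ is large, solutions to the linear equation (\ref{FixedPoint}) with $\mathcal N$ given satisfy
$$\dot y\leq-k_1Hy+k_2HW\sup|\mathcal N|,\qquad y:=(Y\cdot\mathsf GY)^{1/2},$$
for some $k_1,k_2>0$ depending only on $q$. As $W$ is increasing and $H$ is not integrable at $0$, there is a unique bounded solution, and it satisfies $\|Y\|\lesssim\sup|\mathcal N|$.

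We take $\eta$ to be a large multiple of $\kappa$, then $\kappa$ small and $T_0$ large. The contraction principle gives a solution to (\ref{FixedPoint}) with $\|Y\|\lesssim\kappa$. The argument works on a slightly longer interval, so the dependence on the parameters is continuous. The bound $|Y|\lesssim S$ shows that $u$ is $C^1$ on the axis. Finally,
$$(f,\,g,\,b,\,c)=\frac L\eps\,C^{-\Lambda}\left(d_1S^2+d_2C^2,\ (d_1-d_2)SC,\ \eps S(V_2+Y_2),\ C(V_1+Y_1)\right).$$
At $t=-T$ we have $C=\sin(\eps T)$ and $C^{-\Lambda}=1+o(1)$, which gives (\ref{Data}).
\end{proof}

\subsection{Solving Near the Equator}
We now fix $\kappa<1/2$ and continue the solution from Lemma \ref{Axis} into $[-T,0]$. From here on the constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $q,\,j$ and $T_1$, but not on $A_0$ or $n$.

We will use two observations repeatedly. First, by (\ref{Size}),
\begin{equation}\label{Rho}
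N^q\approx1+|P|,\quad \rho\approx(1+|P|)^{1-1/q}\qquad\text{if }|f|\approx|d|\approx1\text{ and }\eps|Q|\leq1.
\end{equation}
Second, suppose that $|P'+\gamma Q|\leq\eta$ and $Q'\geq P-\eta$ on $[t_*,t]$, and that $s:=\sqrt\gamma\,(t-t_*)\leq\pi$. Then variation of constants gives
\begin{equation}\label{Sturm}
P(t)\leq P(t_*)\cos s-\sqrt\gamma\,Q(t_*)\sin s+O(\eta).
\end{equation}

We say that a zero of $P$ has \emph{size $M$} if at this point
$$|f|=1+o(1),\qquad |g|\lesssim M,\qquad |F|\approx M,\qquad |Q|\approx M^{1/2},\qquad FQ>0.$$
The zeros we meet will have size $M_i$ for some $i<j$, and such zeros are simple. The system is unchanged when $(f,g,P,Q)$ is multiplied by $-1$, so it is enough to describe the arcs on which $P>0$. We begin with the rising part of an arc.

\begin{lem}\label{Rise}
There is a nonincreasing function $\delta(T)\in(0,1/2]$, depending only on $q$, with the following property. Let $t_*\in[-T,0)$ be a zero of size $M_i$, where $i<j$, and assume that $Q(t_*)<0$. Then for $t_*<t\leq\min\{t_*+\delta(T),0\}$ the solution exists, and
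$$-Q\approx M_{i+1}^q,\qquad P\approx M_{i+1}^q(t-t_*),\qquad |g|\lesssim M_{i+1},\qquad |f-f(t_*)|\lesssim\eps M_{i+1}.$$
If in addition $t-t_*\approx1$, then $g\approx M_{i+1}$.
\end{lem}

\begin{proof}
Let $B=M_i^{1/2}=M_{i+1}^q$, and recall that $\eps M_i=o(1)$.

We first follow the solution until $P=B^q$. Assume that $f,\,d$ and $F$ stay within a factor $2$ of their initial values, and that $-1/\eps\leq Q\leq Q(t_*)/2$. Then $P'\gtrsim B$, so this stage has length $O(B^{q-1})$. By (\ref{Rho}) and (\ref{Integrable}) we have $\int\rho\,dt\lesssim1/B$. Since $F\approx-B^2$, the last equation in (\ref{ODE}) gives
$$Q\leq Q(t_*)+o(1),\qquad |Q|\lesssim B.$$
Moreover $N\lesssim B$, so $|g'|\lesssim B$ and $|f'|\lesssim\eps M_i$. Hence $f$ and $d$ change by $o(1)$ and $F$ changes by $o(M_i)$. By continuity our assumptions hold throughout this stage.

Let $Q_1\approx-B$ be the value of $Q$ at the end of the first stage. We continue as long as $1/2\leq Q/Q_1\leq2$ and $\omega N^q\leq2P$. Then $P'\approx B$ and $N\lesssim M_{i+1}$, so the first two equations in (\ref{ODE}) give the stated upper bounds for $|g|$ and $|f-f(t_*)|$. In particular $|f|+|d|\lesssim A_0$. Since $P\geq B^q$, the inequality (\ref{Size}) now gives
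$$\omega N^q=(1+o(1))P,\qquad b=(1+o(1))(P/\omega)^{1/q}.$$
As $P$ is increasing, we have $\int_{t_*}^tb\leq Kb(t)$. Here and below $K$ depends only on $q$ and $T$. Writing $F=h\int_{t_*}^tb+O(A_0B^2)$ we obtain
$$|Q'|\leq KP+O(A_0B^2\rho).$$
By (\ref{Integrable}), the integral of the last term over the second stage is at most a multiple of
$$A_0B\int_{B^q}^\infty y^{1-1/q}\,dy=o(B).$$
Therefore $|Q-Q_1|\leq K|Q_1|(t-t_*)^2+o(B)$. The second stage thus lasts until $\min\{t_*+\delta(T),0\}$, provided $K\delta(T)^2\leq1/4$. The last claim follows by integrating $b$, since $M_i=o(M_{i+1})$.
\end{proof}

From now on we write $\delta=\delta(T_1)$. Next we treat the falling part of an arc.

\begin{lem}\label{Fall}
Let $M=M_i$ with $i<j$. Assume that at some $t_*\in[-T,-\delta/2)$ we have
$$|f|=1+o(1),\qquad |g|\lesssim M,\qquad F\approx M,\qquad P\approx M^q,\qquad |Q|\lesssim M^q,$$
and if $i=0$ assume also that $f(t_*)>0$. Then the solution exists until $P=0$ or $t=-\delta/2$, whichever comes first. This happens before $t_*+4$, and up to then $f$ changes by $o(1)$. If $P$ vanishes, then the zero has size $M$.
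\end{lem}

\begin{proof}
We argue by continuity, assuming that $f$ and $\eps g$ stay within a small constant of their initial values and that $\eps|Q|\leq1$. Then (\ref{Rho}) holds, and $g'\geq-2\eps$.

We claim that $F\gtrsim M$. If $i>0$ then $\sigma=o(M)$, so $g(t_*)\gtrsim M$, and the claim follows from $h\geq\delta/2$. If $i=0$ we use that $h$ is positive and decreasing, so that
$$hg\geq\min\{0,(hg)(t_*)\}-o(1).$$
The claim follows because both $F(t_*)$ and $\sigma f(t_*)$ are comparable to $M$.

Thus $Q'\geq P$ and $P'=-\gamma Q+O(\eps)$. By (\ref{Sturm}) the interval has length less than $4$, and $P\lesssim M^q$ on it. It follows that $N+|g|\lesssim M$ and $F\approx M$. Since $Q$ is increasing, the equation for $P$ gives $\int|Q|\lesssim M^q$. As $1/\rho\lesssim M^{1-q}$, we see that $f$ changes by $O(\eps M)=o(1)$.

It remains to estimate $Q$. While $P\geq P(t_*)/2$ we have $\rho F\lesssim M^q$, so $|Q|\lesssim M^q$. When $P$ first reaches $P(t_*)/2$ we have $Q\approx M^q$, by the monotonicity of $Q$. From then on $-P'\approx Q$, and hence $(Q^2)'\approx-(P+M\rho)P'$. Integrating gives
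$$Q^2\approx M^{2q}+M\int_P^{P(t_*)/2}(1+y)^{1-1/q}\,dy.$$
By (\ref{Integrable}) we conclude that $Q\lesssim M^{1/2}$, which closes the continuity argument, and that $Q\approx M^{1/2}$ when $P=0$.
\end{proof}

The next lemma starts the process. This is where we use the sign of $\Lambda$.

\begin{lem}\label{First}
If $T_0$ is large depending on $q$, then $P$ has a first zero $t_0$ in $(-T,0)$. It satisfies $t_0\leq-\kappa T/2+5$, it has size $M_0$, and $f(t_0)=1+o(1)$.
\end{lem}

\begin{proof}
Divide $g,\,b,\,F$ by $L$ and $P,\,Q$ by $L^q$, keeping the same names. As $n\to\infty$, the system (\ref{ODE}) with $f(-T)\to1$ converges on $\{P>0\}$ to the system in which $f\equiv1$, $Q=-P'$ and
$$g'=b=(e^{t^2/2}P)^{1/q},\qquad P''=-(1+F/b)P,\qquad F=|t|g+\kappa T^2.$$
By (\ref{Data}) the data at $t=-T$ lie in a compact set, on which $P>0$, $F<0$, $g\geq-2T$ and $r:=P'/P\geq T/2$. We claim that for the limit system, $F$ reaches zero while $P$ is still positive.

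As long as $P>0$ and $F\leq0$ we have $-2T\leq g<0$ and $|t||g|\geq\kappa T^2$. Hence
$$|t|\geq\frac{\kappa T}2,\qquad F'\geq|g|\geq\kappa T,\qquad r'=-1-r^2-\frac Fb\geq-1-r^2,\qquad \frac{b'}b=\frac{r-|t|}q.$$
The solution can be continued while $P$ is bounded below, so the claim is clear if $r$ stays positive. Otherwise let $\bar t$ be the first zero of $r$. Then $r'(\bar t)\leq0$, so $|F(\bar t)|\leq b(\bar t)$. The inequality for $r'$ shows that $[\bar t-\pi/4,\bar t]\subset[-T,0]$, and that $r\leq1$ on this interval. There $b'/b\leq1-\kappa T/2$. Since $\int b\leq2T$, we conclude that $b(\bar t)\leq1$ when $T_0$ is large. Thus $F$ vanishes before $\bar t+1$, and until then $r\geq-\tan1$. This proves the claim.

Slightly later, and before $-\kappa T/2+1$, both $F$ and $P$ are positive. By compactness of the data and continuous dependence, for large $n$ the original solution has $P>0$ up to a point $t_*\leq-\kappa T/2+1$ at which Lemma \ref{Fall} applies with $i=0$. Taking $\kappa T_0>20$ completes the proof.
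\end{proof}

We now apply Lemmas \ref{Rise} and \ref{Fall} alternately. Suppose that $t_i<-\delta/2$ is a zero of size $M_i$, with $i\leq j-2$. Then $P\neq0$ on $(t_i,\min\{t_i+\delta(T),0\}]$. If $t_i+\delta<-\delta/2$, then up to a change of sign Lemma \ref{Fall} applies at $t_i+\delta$ with $M=M_{i+1}$.

We conclude that the solution exists until it reaches either $t=-\delta/2$ or the $j^{th}$ zero $t_{j-1}$ of $P$. Up to that point $f=1+o(1)$, the zero $t_i$ has size $M_i$, and
\begin{equation}\label{Spacing}
\delta(T)\leq t_{i+1}-t_i\leq5.
\end{equation}
Moreover, if $i\leq j-2$ and $t_i+5<-\delta/2$, then $t_{i+1}$ does occur.

On the last arc $f$ finally changes by a definite amount.

\begin{lem}\label{Last}
Assume that $t_{j-1}<-\delta/2$. Then the solution exists up to the point $\tau$, defined as the next zero of $P$ in $(t_{j-1},0]$ if there is one, and as $0$ otherwise. We have $P>0$ on $(t_{j-1},\tau)$ and $\tau\leq t_{j-1}+5$. If $P(\tau)=0$, then this zero is simple, $Q(\tau)>0$ and $\tau\geq t_{j-1}+\delta$. Finally,
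$$1-f(\tau)\approx A.$$
\end{lem}

\begin{proof}
Let $M=M_j=A/\eps$ and $B=M^q$. Since $P(-T)>0$ and $j$ is even, $P$ is positive just after $t_{j-1}$, and we recall that $f(t_{j-1})=1+o(1)$. We claim that on $[t_{j-1},\tau]$,
\begin{equation}\label{LastBounds}
P\lesssim B,\quad \int|Q|\lesssim B,\quad \eps|Q|=o(B),\quad |g|\lesssim M,\quad |f|\lesssim A_0.
\end{equation}
Up to $\min\{t_{j-1}+\delta,0\}$ this follows from Lemma \ref{Rise}. Beyond $t_{j-1}+\delta$ we argue by continuity, assuming that $\eps|Q|\leq B$ and that $|f|+\eps|g|$ is bounded by a large multiple of $A_0$. Then $g>0$, and since $\sigma=o(B)$ we have
$$\rho F=(1-\eps\sigma)\rho hg+\sigma\rho d\geq-\sigma|d|^q=-o(B).$$
Thus $Q'\geq P-o(B)$ and $P'=-\gamma Q+o(1)$. The bounds for $\tau$ and $P$ follow from (\ref{Sturm}). The function $Q$ is increasing up to an error $o(B)$, so $\int|Q|\lesssim B$, and $Q\gtrsim B$ at a zero of $P$. By (\ref{Size}) we have $N\lesssim M$, which gives the bounds for $g$ and $f$, and $|F|\lesssim M$.

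To bound $Q$, fix any $\eta>0$. Where $\eps|Q|\geq\eta B$, the inequality (\ref{Size}) gives $\rho\lesssim\eta^{1-1/q}B/M$, and hence $|Q'|\lesssim(1+\eta^{1-1/q})B$. Therefore $\eps|Q|\leq(\eta+o(1))B$. This proves (\ref{LastBounds}).

It follows from (\ref{Size}) and (\ref{LastBounds}) that
$$1/\rho=\omega^{-1/q}P^{1/q-1}+o(M/B)$$
uniformly on $[t_{j-1},\tau]$. Using the equation for $P$, integrating by parts and recalling that $\omega'=h\omega$, we get
\begin{align*}
-\gamma\int_{t_{j-1}}^\tau\frac Q\rho\,dt&=\int_{t_{j-1}}^\tau\omega^{-1/q}P^{1/q-1}P'\,dt+o(M)\\
&=q\,(P/\omega)^{1/q}(\tau)+\int_{t_{j-1}}^\tau h\,(P/\omega)^{1/q}\,dt+o(M).
\end{align*}
The first two terms on the last line are nonnegative and $O(M)$. By Lemma \ref{Rise}, the interval $[t_{j-1},t_{j-1}+\delta/4]$ contributes at least a fixed multiple of $M$ to the integral. Since $\eps M=A$ and $\eps\Lambda g=o(1)$, the first equation in (\ref{ODE}) gives $1-f(\tau)\approx A$.
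\end{proof}

\subsection{Proof of Theorem \ref{Main}}
\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Fix $\kappa$ and $T_0$ as in Lemmas \ref{Axis} and \ref{First}. Choose an even integer $j$, and then $T_1>T_0$, such that
$$(2q)^{j-1}<1/2,\qquad (j-1)\delta(T_0)>T_0,\qquad \kappa T_1/2>5j+10.$$
The constants in Lemma \ref{Last} do not depend on $A_0$. We may thus choose $A_0>1$ so that, whenever that lemma applies, $f(\tau)>0$ if $A=A_0^{-1}$ and $f(\tau)<0$ if $A=A_0$. Now fix any sufficiently large $n$.

Let $U\subset\mathcal R$ be the set of parameters for which $t_{j-1}$ exists and is less than $-\delta/2$. Since the zeros are simple, $U$ is relatively open, and the functions
$$\Gamma_1=\tau+P(\tau),\qquad \Gamma_2=f(\tau)$$
are continuous on $U$. We have $\Gamma_1\leq0$ exactly when $P(\tau)=0$, and $\Gamma_1=0$ exactly when in addition $\tau=0$.

The set $\mathcal K=\{\Gamma_1\leq0\}$ is a compact subset of $U$. Indeed, on $\mathcal K$ we have $t_{j-1}\leq-\delta$. By (\ref{Spacing}) and continuous dependence, the solution for a limit of such parameters also has $j$ zeros in $(-T,-\delta]$.

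Take a continuous function $\chi:\mathcal R\to[0,1]$, compactly supported in $U$, that equals $1$ on $\mathcal K$. Define on $\mathcal R$
$$\widehat\Gamma_1=\chi\Gamma_1+(1-\chi),\qquad \widehat\Gamma_2=\chi\Gamma_2+(1-\chi)(1-A).$$
By (\ref{Spacing}) and the choice of $j$, the side $\{T=T_0\}$ does not meet $U$, so $\widehat\Gamma_1=1$ there. By Lemma \ref{First}, (\ref{Spacing}) and Lemma \ref{Last}, the side $\{T=T_1\}$ lies in $U$ and has $\tau<0$, so $\widehat\Gamma_1<0$ there. The function $\widehat\Gamma_2$ is positive on $\{A=A_0^{-1}\}$ and negative on $\{A=A_0\}$.

The Poincar\'e--Miranda theorem gives a common zero of $\widehat\Gamma_1$ and $\widehat\Gamma_2$. This point lies in $\mathcal K$, so $\Gamma_1=\Gamma_2=0$ there. In other words, (\ref{Goal}) holds.

We extend the solution to $t>0$ using (\ref{Reflection}). The resulting map $u$ is $\lambda$-homogeneous, is $C^1$ with $Eu\neq0$ away from the origin, and solves (\ref{Equation}) off the $x_n$-axis. The axis has codimension at least two, so a cutoff argument shows that $u$ is a weak solution in $\mathbb R^n\setminus\{0\}$. There the system is nondegenerate, so $u$ is smooth by Schauder theory. Since $0<(2q)^j<1/2$, the definition (\ref{Parameters}) gives $n^{-1/2}\leq\Lambda\leq n^{-1/4}$ for large $n$. Finally, $|\nabla u|=O(R^{-\Lambda})$ and the stress is $O(R^{-q\Lambda})$. Hence $u\in W^{1,p}_{loc}(\mathbb R^n)$, and another cutoff removes the origin.
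\end{proof}

\section{Proof of Theorem \ref{Nondegenerate}}\label{NondegenerateSection}
Near the origin $|Eu|$ is large, so the smooth integrand is a small perturbation of the homogeneous one. To exploit this we use the spaces $X^k_\beta$ of maps on $\mathbb R^n\setminus\{0\}$ with finite norm
$$\sup_{r>0}\,r^{-\beta}\|\phi(r\,\cdot)\|_{C^{k,1/2}(\overline{B_2}\setminus B_1)}.$$
We need a standard fact from the theory of conical points (see \cite{K}, and \cite{MP} for H\"older spaces). If $\mathcal L$ is a second order, strongly elliptic system with smooth coefficients on $\mathbb R^n\setminus\{0\}$, and $|x|^2\mathcal L$ commutes with dilations, then $\mathcal L:X^2_\beta\to X^0_{\beta-2}$ is an isomorphism for all $\beta$ outside a discrete subset of $\mathbb R$.

\begin{proof}[{\bf Proof of Theorem \ref{Nondegenerate}}]
The Euler--Lagrange system of $\int(\eta^2+|Ev|^2)^{p/2}\,dx$ can be written as
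$$\mathcal F_\eta(v):=\dv Ev+\frac{p-2}2\,\frac{(Ev)\nabla|Ev|^2}{\eta^2+|Ev|^2}=0.$$
Let $u$ be the solution from Theorem \ref{Main}, and let $\mathcal L$ be the linearization of $\mathcal F_0$ at $u$. Since $u$ is homogeneous and $Eu\neq0$, the fact above applies. Fix $\beta\in(\lambda,\lambda+2\Lambda)$ for which $\mathcal L$ is invertible, and a cutoff $\chi\in C_0^\infty(B_3)$ that equals $1$ in $B_2$. In this proof constants may depend on $u$, $\beta$ and $\chi$.

On an annulus of radius $r\leq3$, a map $\phi\in X^2_\beta$ has size $O(\|\phi\|r^{\beta-\lambda})$ relative to $u$, and $\eta^2/|Eu|^2=O(\eta^2r^{2\Lambda})$. Thus, for small $\eta$ and $s$, the map
$$\phi\mapsto\mathcal L^{-1}\left[\chi\left(\mathcal L\phi-\mathcal F_\eta(u+\phi)\right)\right]$$
has norm $O(\eta^2+s^2)$ and Lipschitz constant $O(\eta^2+s)$ on the ball of radius $s$ in $X^2_\beta$. Taking $s=\eta$ small we obtain a fixed point $\phi$.

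The map $v=(u+\phi)/\eta$ satisfies $\mathcal F_1(v)=0$ in $B_2\setminus\{0\}$, where it is smooth, and $|Ev|$ is comparable to $|x|^{\lambda-1}$. As before, $v$ is a weak solution across the origin. By convexity it is a minimizer.
\end{proof}

\section{Some Questions}\label{Questions}
We end with some problems that the construction does not reach.

\begin{enumerate}
\item We have not estimated $n_0(p)$. Are there singular solutions to (\ref{Equation}) when $n=3$, say for $p$ close to $1$?

\item The integral (\ref{Integrable}) diverges when $p\geq3/2$. Does Lipschitz regularity hold in all dimensions when $3/2\leq p<2$?

\item Our solutions are H\"older continuous, with exponent close to $1$. Can a solution to (\ref{Equation}) be discontinuous, or unbounded?

\item The examples are not divergence-free, and the expansion $d\approx1$ in the directions transverse to the axis plays an essential role in the stiff layers. It would be interesting to find a counterpart of this mechanism for shear-thinning incompressible fluids.
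\end{enumerate}

\end{document}
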